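\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\def\mg{\mathfrak g}
\def\mh{\mathfrak h}
\def\sl{\mathfrak{sl}}
\def\p{\partial}
\def\ba{\mathbf a}
\def\bc{\mathbf c}
\def\be{\mathbf e}
\def\bm{\mathbf m}
\def\br{\mathbf r}
\def\cd{\mathcal D}
\def\cp{\mathcal P}
\def\cR{\mathcal R}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\Wh}{Wh}

\begin{document}

\title[Harish-Chandra modules over Yangians]{Classification of simple Harish-Chandra modules over Yangians}
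\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\mg$ be any complex simple Lie algebra and $Y$ its Yangian. We classify the simple $Y$-modules with finite dimensional weight spaces. They are parametrized, without repetition, by a subdiagram $J$ with components of types $A$ and $C$, a tuple of rational functions satisfying explicit conditions at the nodes of $J$, a point in an explicit open subset of a torus, and a coset in the Weyl group. Each of them arises from a Whittaker module by the weighting functor and a Weyl group twist. In types $A$ and $C$, we also classify the corresponding simple Whittaker modules with finite dimensional Whittaker spaces, and describe the simple modules that are torsion free of finite rank over the Cartan subalgebra.
\end{abstract}

\vskip 5pt
\noindent{\em 2020 Math. Subj. Class.:} 17B37, 17B10, 17B20

\section{Introduction}

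A basic problem for an algebra with a weight decomposition is to classify its simple weight modules with finite dimensional weight spaces, here called Harish-Chandra modules. For a complex simple Lie algebra $\mg$, Fernando \cite{F} reduced this problem to cuspidal modules, on which all root vectors act injectively, and showed that these occur only in types $A$ and $C$. Mathieu \cite{Ma} classified the simple cuspidal modules by twisted localization. Britten and Lemire \cite{BL} then realized them inside tensor products. For current algebras such as $\mg[s]$, the problem was solved in \cite{BLL,La} by means of evaluation modules.

The Yangian $Y=Y(\mg)$ is the standard quantization of $U(\mg[s])$. Its finite dimensional simple modules were classified by Tarasov \cite{T} for $\sl_2$ and by Drinfeld \cite{D2} in general. Highest weight modules with finite dimensional weight spaces are treated in \cite{Z,HZ}. Modules that are locally finite over the much larger Gelfand--Tsetlin subalgebra were studied, for truncations of $Y$, in \cite{FMO,KTWWY}. Zhou, Tan and Xia \cite{ZTX} classified the simple weight $Y(\sl_2)$-modules having a one dimensional weight space, and found simple modules whose weight spaces all have dimension two. To our knowledge, the classification of all simple Harish-Chandra $Y$-modules has remained open, even for $\sl_2$. The method for current algebras does not carry over: $Y$ has no evaluation homomorphism outside type $A$, and tensor products of simple modules need not be simple.

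In this paper we solve the problem for every $\mg$. Our description in terms of Whittaker modules follows an idea that Zhao and Liu \cite{ZL} used for polynomial vector fields. A non-singular Whittaker module for a suitable commutative subalgebra is free over the Cartan subalgebra. It is determined by its Whittaker vectors, and Nilsson's weighting functor \cite{N} turns it into weight modules. We show that the same mechanism works for $Y$, see Theorems \ref{dec} and \ref{equiv}. Up to the Weyl group, a simple Harish-Chandra module is a weighting of a simple Whittaker module. Weighting that Whittaker module at other points produces a highest weight module. We determine exactly which highest weights occur and which of them give the same Whittaker module. This yields a complete and irredundant list, see Theorem \ref{main}. As consequences, simple cuspidal $Y$-modules are subquotients of tensor modules, see Corollary \ref{tensor}, and we obtain the simple Whittaker modules in types $A$ and $C$, see Theorem \ref{whit}.

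Changing the point of weighting amounts to Mathieu's twisted localization, and we use the theorems of Fernando and Mathieu for $\mg$. For $U(\mg)$, tensor decompositions like Theorem \ref{dec} appear in \cite{LL,L}. In \cite{LL} such a decomposition relates Whittaker and cuspidal $\sl_{n+1}$-modules.

All vector spaces are complex. We write $\C^*$ for the nonzero complex numbers and $\Z_{\ge0}$ for the nonnegative integers.

\section{Preliminaries}

\subsection{Yangians}
Let $\mh$ be a Cartan subalgebra of $\mg$, with roots $\Phi$, positive roots $\Phi^+$, simple roots $\alpha_i$ $(i\in I)$, root lattice $Q$ and Weyl group $W$. For $\alpha\in\Phi^+$ let $(e_\alpha,h_\alpha,f_\alpha)$ be an $\sl_2$-triple, written $(e_i,h_i,f_i)$ if $\alpha=\alpha_i$. A subset $S\subset I$ determines $\mg_S,\Phi_S,Q_S,W_S$ as usual. Put $b_{ij}=(\alpha_i,\alpha_j)/2$ and $d_i=b_{ii}$.

The Yangian $Y$ is generated by $x^\pm_{i,r},\xi_{i,r}$ $(i\in I,\ r\ge0)$, subject to the Serre relations and
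\begin{gather*}
[\xi_{i,r},\xi_{j,l}]=0,\qquad [\xi_{i,0},x^\pm_{j,l}]=\pm2b_{ij}x^\pm_{j,l},\qquad [x^+_{i,r},x^-_{j,l}]=\delta_{ij}\xi_{i,r+l},\\
[y_{i,r+1},x^\pm_{j,l}]-[y_{i,r},x^\pm_{j,l+1}]=\pm b_{ij}(y_{i,r}x^\pm_{j,l}+x^\pm_{j,l}y_{i,r})\qquad(y=\xi,\ x^\pm).
\end{gather*}
The generators with $r=0$ generate a copy of $U(\mg)$, with $\xi_{i,0}=d_ih_i$. Generators attached to orthogonal nodes commute. Set $\xi_i(u)=1+\sum_r\xi_{i,r}u^{-r-1}$ and
$$\cp_i=\Big\{\frac{p(u+d_i)}{p(u)}\ \Big|\ p\text{ a monic polynomial}\Big\},\qquad \psi_i^{a,k}=\frac{u-a+kd_i}{u-a}\quad(a,k\in\C).$$
Note that $\psi_i^{a,k}\in\cp_i$ for $k\in\Z_{\ge0}$. We use the following known facts.

\begin{enumerate}[(Y1)]
\item For the filtration by the index $r$, we have $\operatorname{gr}Y\cong U(\mg[s])$, see \cite{Le,GRW}.
\item For each $\Psi=(\Psi_i)\in(1+u^{-1}\C[[u^{-1}]])^I$ there is a unique simple module $L(\Psi)$ with a vector $v\neq0$ such that $x^+_{i,r}v=0$ and $\xi_i(u)v=\Psi_i v$. It is generated from $v$ by the $x^-_{i,r}$. Its $\mh$-weight spaces are finite dimensional if and only if all $\Psi_i$ are rational \cite[\S3]{HZ}. It is finite dimensional if and only if $\Psi_i\in\cp_i$ for all $i$ \cite{D2}. We denote the weight of $v$ by $\lambda_\Psi$.
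\item $Y$ is a Hopf algebra in which $\mg$ is primitive, and $L(\Psi\Psi')$ is a subquotient of $L(\Psi)\otimes L(\Psi')$. For $a\in\C$ there is an automorphism of $Y$ fixing $\mg$ that replaces $\Psi(u)$ by $\Psi(u-a)$. See \cite[\S12.1]{CP} and \cite{HZ}.
\item Let $I=\{i\}$. Then $L(\psi_i^{a,k})$ restricts to the simple $\sl_2$-module of highest weight $k$. Every rational $\psi$ has a factorization $\psi=\prod_l\psi_i^{a_l,k_l}$ such that $L(\psi)\cong\bigotimes_lL(\psi_i^{a_l,k_l})$, see \cite{T} and \cite[\S3.3]{Mo}.
\end{enumerate}

By (Y1), the adjoint action of $\mg$ on $Y$ is locally finite. By complete reducibility, $\mg[s]$ lifts to an $\ad\mg$-submodule $\mathcal G\subset Y$. The ordered monomials in a homogeneous weight basis of $\mathcal G$ span $Y$, for any ordering. Moreover, the adjoint group of $\mg$ acts on $Y$. Fixing a lift of each $w\in W$, we can twist a module $M$ to a module ${}^wM$, whose weights are the $w$-translates of those of $M$.

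For $S\subset I$ put $L(\Psi)_S=\bigoplus_{\gamma\in Q_S}L(\Psi)_{\lambda_\Psi+\gamma}$. If $S$ is connected, this is the simple $Y(\mg_S)$-module of highest weight $(\Psi_i)_{i\in S}$. Indeed, a vector of maximal weight in a proper submodule would be killed by all $x^+_{i,r}$ with $i\in I$.

\subsection{Harish-Chandra modules}
A \emph{Harish-Chandra module} is a direct sum of finite dimensional $\mh$-weight spaces. It is \emph{cuspidal} if all root vectors of $\mg$ act injectively.

For a root vector $e$ and a module $M$, let $M[e]$ be the set of vectors killed by a power of $e$. Since $\ad e$ is locally nilpotent, $M[e]$ is a submodule. So on a simple module over $\mg$ or $Y$, each root vector is either injective or locally nilpotent. For such a module let $\Phi^{\rm inj}$ be the set of roots whose vectors are injective, and put
$$\cR(M)=(\Phi\setminus\Phi^{\rm inj})\cup(-\Phi^{\rm inj}),\qquad \Phi^{\rm c}(M)=\Phi^{\rm inj}\cap(-\Phi^{\rm inj}).$$
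For $S\subset I$ put $\cR_S=\Phi^+\cup\Phi_S$.

\begin{theorem}[Fernando \cite{F}]\label{fer}
\begin{enumerate}[$($a$)$]
\item A finitely generated Harish-Chandra $\mg$-module has finite length.
\item If $M$ is a simple Harish-Chandra $\mg$-module, then $\cR(M)=w\cR_S$ for a unique $S\subset I$ and a unique coset $wW_S$. The set $\Phi^{\rm c}(M)$ is a union of irreducible components of $w\Phi_S$.
\item Simple cuspidal $\mg$-modules exist only in types $A$ and $C$.
\end{enumerate}
\end{theorem}

By (a), a simple Harish-Chandra $Y$-module contains a simple $\mg$-submodule. The two have the same injective roots, so (b) holds for $Y$ too. The next proof follows the approach of \cite{DMP}.

\begin{lemma}\label{hw}
\begin{enumerate}[$($a$)$]
\item Let $M$ be a simple Harish-Chandra $Y$-module on which every $e_\alpha$, $\alpha\in\Phi^+$, is locally nilpotent. Then $M\cong L(\Psi)$ with $\Psi$ rational.
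\item Let $\Psi$ be rational and $S=\{i\mid\Psi_i\in\cp_i\}$. Then $f_\alpha$ is locally nilpotent on $L(\Psi)$ if and only if $\alpha\in\Phi_S$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) We have $\cR(M)=\cR_S$ for some $S$. Thus $f_\alpha$ is locally nilpotent for $\alpha\in\Phi_S$, and injective for $\alpha\in\Theta:=\Phi^+\setminus\Phi_S$.

Let $\alpha\in\Theta$ and $\mu\in\mh^*$. We claim that $M_{\mu+m\alpha}=0$ for large $m$. The dimensions of these spaces are non-increasing in $m$. If they stabilize at a positive value, then $f_\alpha$ identifies the spaces for large $m$. So the Casimir element of the $\sl_2$ attached to $\alpha$ has only finitely many eigenvalues on them. But $e_\alpha$ kills vectors of weight $\mu+m\alpha$ for arbitrarily large $m$, and these have eigenvalues $(\mu(h_\alpha)+2m+1)^2$. This proves the claim.

There is a weight $\mu$ such that no $\mu+\alpha$ with $\alpha\in\Theta$ is a weight. Otherwise we obtain weights $\mu+\sum_{\alpha\in\Theta}m_\alpha\alpha$ with all $m_\alpha\geq0$ and some $m_\alpha$ unbounded. Applying the injective operators $f_\gamma$ with $\gamma\in\Theta\setminus\{\alpha\}$ contradicts the claim.

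Order a basis of $\mathcal G$ so that the vectors with weight in $\Theta$ come last. As $M=YM_\mu$, all weights of $M$ lie in $\mu+Q_S-\Z_{\ge0}\Theta$. The sum of the weight spaces with weight in $\mu+Q_S$ is a sum of finite dimensional simple $\mg_S$-modules having a common weight. So it is finite dimensional. A maximal weight space in it is killed by all $x^+_{i,r}$, and contains a common eigenvector of the $\xi_{i,r}$. Now apply (Y2).

(b) As in (a), $f_\alpha$ is locally nilpotent exactly for $\alpha\in\Phi_S$, for some $S$. We have $i\in S$ if and only if $L(\Psi)_{\{i\}}$ is finite dimensional, that is, $\Psi_i\in\cp_i$.
\end{proof}

\subsection{The exponent in rank one}
Let $M(k)$ be the Verma module over $\sl_2$ with highest weight $k$. Fix a node $i$. Suppose that the $Y(\mg_{\{i\}})$-module $L(\psi)$ is infinite dimensional with bounded weight multiplicities. Then exactly one factor in (Y4) is infinite dimensional. Hence, for some $a$, some $k\notin\Z_{\ge0}$ and some finite dimensional $V$,
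\begin{equation}\label{exp}
\psi\in\cp_i\psi_i^{a,k}\qquad\text{and}\qquad L(\psi)\cong M(k)\otimes V\ \text{ over }\sl_2.
\end{equation}
Since the character of $V$ is symmetric, the character of $L(\psi)$ determines $k$. We call $k$ the \emph{exponent} of $\psi$ and denote it by $\ex\psi$.

\begin{lemma}\label{exlem}
If $\psi\in\cp_i\psi_i^{a,k'}$ with $k'\notin\Z$, then $\ex\psi\in k'+\Z_{\ge0}$.
\end{lemma}
\begin{proof}
By (Y3), $L(\psi)$ is a subquotient of $M(k')\otimes V'$ with the same highest weight, where $V'$ is finite dimensional. So $k=\ex\psi$ is defined. If $m,m'$ are the highest weights of $V,V'$, then $k+m=k'+m'$. All Verma modules involved are simple, so $M(k-m)$ is a composition factor of $M(k')\otimes V'$. Thus $(k-m)-(k'-m')=2(k-k')$ is nonnegative.
\end{proof}

Put
$$\Lambda=\{k\in\C\mid \operatorname{Re}k>-1\}\cup\{k\in\C\mid\operatorname{Re}k=-1,\ \operatorname{Im}k>0\}.$$
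Then $\Lambda+1\subset\Lambda$, and for $k\notin\Z$ exactly one of $k$ and $-k-2$ lies in $\Lambda$.

\subsection{Oscillator modules}
Call $J\subset I$ \emph{special} if each connected component of $J$ has type $A_n$ $(n\ge1)$ or $C_n$ $(n\ge2)$. The empty set is special. For each connected special $K$, number its nodes $1,\dots,n$ along the diagram, once and for all, with node $1$ long in type $C$. We call node $1$ the \emph{marked} node and also denote it by $o$. The roots
$$\Sigma_K=\{\beta_j=\alpha_1+\dots+\alpha_j\mid 1\le j\le n\}$$
form a basis of $Q_K$, and the $f_{\beta_j}$ commute.

Let $\p_j=\p/\p t_j$ and $\mathcal E=\sum_jt_j\p_j$. Recall the following simple $\mg_K$-modules $O^k$ of highest weight $k\omega_o$, where $\omega_o$ is the fundamental weight at $o$.
\begin{itemize}
\item In type $A_n$, let $k\notin\Z_{\ge0}$ and $O^k=\C[t_1,\dots,t_n]$. The root vectors act by $f_{\beta_j}=t_j$, $e_{\beta_j}=(k-\mathcal E)\p_j$ and $t_i\p_j$ $(i\ne j)$.
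\item In type $C_n$, let $k=-\frac12$ and let $O^k$ consist of the even polynomials. Up to scalars, the root vectors act by $t_it_j$, $\p_i\p_j$ and $t_i\p_j$ $(i\ne j)$. We normalize $f_{\beta_j}=t_1t_j$.
\end{itemize}
In both cases, the $t_i\p_j$ correspond to the roots of $\mg_{K\setminus\{o\}}$.

For $\bc\in\C^n$, the same operators act on the span $F^k_\bc$ of the monomials $\prod_jf_{\beta_j}^{c_j+m_j}$, $\bm\in\Z^n$. In these monomials, the exponent of $t_j$ runs over $\nu_j+\Z$, where
$$\nu_j=c_j,\quad\text{except that}\quad\nu_1=2c_1+c_2+\dots+c_n\ \text{ in type }C.$$
The following is immediate:
\begin{equation}\label{ker}
\begin{aligned}
t_i\p_j\text{ has a nonzero kernel on }F^k_\bc&\iff\nu_j\in\Z,\\
\p_i\p_j\text{ has a nonzero kernel on }F^k_\bc&\iff\nu_i\in\Z\text{ or }\nu_j\in\Z,\\
(k-\mathcal E)\p_j\text{ has a nonzero kernel on }F^k_\bc&\iff\nu_j\in\Z\text{ or }k-\textstyle\sum_ic_i\in\Z.
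\end{aligned}
\end{equation}

The next lemma is known. We include a proof in the form we need.

\begin{lemma}\label{osc}
For every $a\in\C$, the $\mg_K$-module $O^k$ extends to a simple $Y(\mg_K)$-module of highest weight $(\psi_o^{a,k},1,\dots,1)$.
\end{lemma}
\begin{proof}
In type $A$, an extension is given by the evaluation homomorphism \cite[\S12.1]{CP}. In type $C$ we use Drinfeld's first presentation \cite{D1,GRW}. It has generators $\mg_K$ and a second copy $\mathsf J(\mg_K)$ of the adjoint module. The only defining relation that does not hold automatically for $\mathsf J=0$ has the form
$$[\mathsf J(x),\mathsf J([y,z])]+[\mathsf J(y),\mathsf J([z,x])]+[\mathsf J(z),\mathsf J([x,y])]=R(x,y,z)\in U(\mg_K).$$
The left side lies in an equivariant image of the kernel of the bracket $\bigwedge^2\mg_K\to\mg_K$. This kernel is the simple module attached to the partition $(3,1)$. As a $\mg_K$-module, the Weyl algebra is a sum of symmetric powers of the natural module. So $R(x,y,z)$ maps to zero in the Weyl algebra, and $\mathsf J=0$ defines an extension.

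Let $v$ be the highest weight vector of an extension. For $j\ne o$, the weight $k\omega_o-\alpha_j$ does not occur, so $\Psi_j=1$. The weights $k\omega_o$ and $k\omega_o-\alpha_o$ have multiplicity one, and
$$[\xi_{o,1}-\tfrac12\xi_{o,0}^2,\,x^-_{o,r}]=-2d_ox^-_{o,r+1}.$$
Hence $x^-_{o,r}v=a^rx^-_{o,0}v$ for some $a$, which gives $\Psi_o=\psi_o^{a,k}$. By (Y3), every value of $a$ occurs.
\end{proof}

\section{Whittaker modules and the weighting functor}

In this section $J$ is a fixed special subset. The letter $K$ denotes a component of $J$, and $\Sigma=\bigcup_K\Sigma_K$. The standard basis of $\C^\Sigma$ is $\{\be_\beta\}$, and $\be_o$ means $\be_{\alpha_o}$. The part of $\bc\in\C^\Sigma$ belonging to $K$ is denoted by $\bc_K$.

\subsection{A tensor decomposition}
The $f_\beta$, $\beta\in\Sigma$, commute and are locally $\ad$-nilpotent. So they generate an Ore set, see \cite[Lemma 4.2]{Ma}. We denote the localizations of $Y$ and of a module $M$ by $Y_\Sigma$ and $M_\Sigma$, and write $f^\bm=\prod_\beta f_\beta^{m_\beta}$.

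The set $\Sigma\cup\{\alpha_i\mid i\notin J\}$ is a basis of $Q$. Let $z_\beta\in\mh$, $\beta\in\Sigma$, be the corresponding members of the dual basis. Then $f_\beta z_\gamma=(z_\gamma+\delta_{\beta\gamma})f_\beta$. Let $\cd\subset Y_\Sigma$ be the subalgebra generated by the $f_\beta^{\pm1}$ and $z_\beta$, and let $H$ be its centralizer.

\begin{theorem}\label{dec}
Multiplication gives an isomorphism $\cd\otimes H\cong Y_\Sigma$.
\end{theorem}
\begin{proof}
The $\ad z_\beta$ are diagonalizable with integer eigenvalues. So $Y_\Sigma=\bigoplus_\bm f^\bm Z$, where $Z$ is the centralizer of the $z_\beta$. Let $\sigma_\beta(y)=f_\beta yf_\beta^{-1}$. Since $(\sigma_\beta-1)^m(y)=(\ad f_\beta)^m(y)f_\beta^{-m}$, the $\log\sigma_\beta$ are commuting locally nilpotent derivations of $Z$. Their common kernel is $H$. The $z_\gamma$ are central in $Z$, and $(\log\sigma_\beta)(z_\gamma)=\delta_{\beta\gamma}$. Taylor expansion gives $Z=\C[z]\otimes H$.
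\end{proof}

\subsection{The weighting functor}
Fix $\ba\in(\C^*)^\Sigma$. A $Y$-module $X$ is a \emph{Whittaker module} of type $\ba$ if each $f_\beta-a_\beta$ is locally nilpotent on $X$. Let $\Wh(X)$ be the common kernel of these operators. For $\br\in\C^\Sigma$ put
$$\mathfrak W_\br(X)=\bigoplus_{\br'\in\br+\Z^\Sigma}X\Big/\sum_\beta(z_\beta-r'_\beta)X.$$
An element $y$ with $[z_\beta,y]=m_\beta y$ for all $\beta$ maps the summand $\br'$ to the summand $\br'+\bm$. This makes $\mathfrak W_\br(X)$ a module. It is the weighting functor of \cite{N}. Consider the simple $\cd$-modules
$$\mathcal B_\ba=\cd\Big/\sum_\beta\cd(f_\beta-a_\beta),\qquad \mathcal N_\br=\cd\Big/\sum_\beta\cd(z_\beta-r_\beta).$$
The following is the Yangian version of \cite[Lemma 4.1]{ZL} and of the Skryabin type equivalence in \cite[\S4.3]{ZL}.

\begin{theorem}\label{equiv}
\begin{enumerate}[$($a$)$]
\item The functor $E\mapsto\mathcal B_\ba\otimes E$ is an equivalence from $H$-modules to Whittaker modules of type $\ba$, with inverse $\Wh$. In particular, Whittaker modules are free over $\C[z]$.
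\item The functor $E\mapsto\mathcal N_\br\otimes E$ is an equivalence from $H$-modules to those $Y_\Sigma$-modules on which $(z_\beta)$ is diagonalizable with eigenvalues in $\br+\Z^\Sigma$.
\item $\mathfrak W_\br(\mathcal B_\ba\otimes E)\cong\mathcal N_\br\otimes E$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) On a Whittaker module $X$ the $f_\beta$ are bijective, so $X$ is a module over $\cd\otimes H$. The elements $f_\beta-a_\beta$ and $f_\beta^{-1}z_\beta$ satisfy the relations of a Weyl algebra. A module over this Weyl algebra on which the $f_\beta-a_\beta$ are locally nilpotent is a direct sum of copies of the polynomial module. The module $\mathcal B_\ba\cong\C[z]$ is one such copy. Hence the natural map $\mathcal B_\ba\otimes\Wh(X)\to X$ is an isomorphism.

(b) The inverse functor takes the $\br$-eigenspace, since the $f^\bm$ identify all eigenspaces.

(c) The eigenspaces of $\mathfrak W_\br(\mathcal B_\ba)$ are one dimensional, so this module is $\mathcal N_\br$.
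\end{proof}

For $\bc\in\C^\Sigma$, let $\theta_\bc$ be the automorphism of $\cd\otimes H$ that fixes $H$ and the $f_\beta$, and sends $z_\beta$ to $z_\beta-c_\beta$. For a $Y_\Sigma$-module $T$, let $T^\bc$ be the same space with $y$ acting as $\theta_\bc(y)$. By Theorem \ref{equiv},
$$\mathfrak W_\br(X)^\bc\cong\mathfrak W_{\br-\bc}(X).$$
The element $\theta_\bc(y)$ is polynomial in $\bc$, and equals $f^{-\bc}yf^\bc$ for $\bc\in\Z^\Sigma$. Hence $T^\bc\cong T$ for $\bc\in\Z^\Sigma$, and in general
\begin{equation}\label{theta}
\theta_\bc(y)=\sum_{\bm\in\Z_{\ge0}^\Sigma}\prod_\beta\binom{-c_\beta}{m_\beta}\cdot\Big(\prod_\beta(\ad f_\beta)^{m_\beta}\Big)(y)\,f^{-\bm}.
\end{equation}
This is Mathieu's twisting automorphism. Formula \eqref{theta} also defines twisting over $U(\mg_K)_{\Sigma_K}$, where only $\bc_K$ matters. For instance, $(O^k_{\Sigma_K})^\bc\cong F^k_\bc$.

\begin{lemma}\label{twist}
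Let $N$ and $V$ be modules over $Y$, or over $\mg_K$ with $\Sigma=\Sigma_K$. If $V$ is finite dimensional, then $((N\otimes V)_\Sigma)^\bc\cong(N_\Sigma)^\bc\otimes V$.
\end{lemma}
\begin{proof}
On $N_\Sigma\otimes V$, the element $f_\beta$ acts as $(f_\beta\otimes1)u_\beta$, where $u_\beta=1+f_\beta^{-1}\otimes f_\beta$ is unipotent. So it is bijective. The natural map $(N\otimes V)_\Sigma\to N_\Sigma\otimes V$ is an isomorphism, because $V$ has a filtration on whose quotients the $f_\beta$ vanish. The operator $\prod_\beta u_\beta^{c_\beta}$ intertwines the two twisted actions when $\bc$ is integral. The intertwining identity is polynomial in $\bc$, so it holds for all $\bc$.
\end{proof}

We use Mathieu's classification in the following form.

\begin{theorem}[{\cite[\S\S4, 8, 9]{Ma}}, see also \cite{BL}]\label{mat}
Every simple cuspidal $\mg_K$-module is a subquotient of some $F^k_\bc\otimes V$ with $V$ finite dimensional.
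\end{theorem}

Indeed, Mathieu shows that such a module is a twisted localization of a simple module of highest weight $k\omega_o+\mu$. Here $\mu$ is dominant integral, $k\notin\Z_{\ge0}$ in type $A$, and $k=-\frac12$ in type $C$. That highest weight module is a subquotient of $O^k\otimes V$, and Lemma \ref{twist} applies.

\subsection{Socles}
In this subsection $T$ is a simple $Y_\Sigma$-module that is a Harish-Chandra module. Every $T^\bc$ has the same properties.

\begin{lemma}\label{socle}
\begin{enumerate}[$($a$)$]
\item $T$ has a smallest nonzero $Y$-submodule $\soc T$, and $(\soc T)_\Sigma=T$.
\item A root vector with a nonzero kernel on $T$ is locally nilpotent on $\soc T$.
\item If all $e_\beta$, $\beta\in\Sigma$, are injective on $T$, then $T$ is simple over $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every nonzero $Y$-submodule $L$ satisfies $L_\Sigma=T$. So each vector of $T$ is moved into $L$ by some $f^\bm$ with $\bm\ge0$. By Theorem \ref{fer}(a), $T$ has a simple $\mg$-submodule $N$. Then $L$ meets $N$, and hence contains $YN$. This proves (a). Part (b) follows because $T[e]$ is a $Y$-submodule. In (c), $f_\beta e_\beta$ is injective, hence bijective, on each weight space of $\soc T$. So $\soc T=(\soc T)_\Sigma=T$.
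\end{proof}

We say that $F^k_\bc$ is a \emph{model for $T$ at $K$} if $T$ contains a nonzero $U(\mg_K)_{\Sigma_K}$-submodule that is a subquotient of some $F^k_\bc\otimes V$, with $V$ finite dimensional. Since localization is exact, we may take this to be a subquotient over $U(\mg_K)_{\Sigma_K}$. By Lemma \ref{twist}, $F^k_{\bc+\bc'_K}$ is then a model for $T^{\bc'}$.

\begin{lemma}\label{test}
If $F=F^k_\bc$ is a model for $T$ at $K$, then a root vector $e$ of $\mg_K$ is injective on $T$ if and only if it is injective on $F$.
\end{lemma}
\begin{proof}
Let $T'\subset T$ be the submodule in the definition.

Suppose that $e$ is injective on $F$. Then it is injective on $F\otimes V$. In each $U(\mg_K)_{\Sigma_K}$-submodule of $F\otimes V$, weight multiplicities are finite and constant on $Q_K$-cosets. So $e$ is bijective on each such submodule, and therefore on $T'$. If $T[e]\ne0$, then some $f^\bm$ moves a nonzero vector of $T'$ into $T[e]$. The factors of $f^\bm$ from the other components commute with $e$ and can be cancelled. This gives $T'[e]\neq0$, a contradiction.

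Suppose now that $F[e]\ne0$. As $F$ is simple over $U(\mg_K)_{\Sigma_K}$, it is the localization of $F[e]$. So $F\otimes V$ is the localization of $F[e]\otimes V$. Thus every vector of $F\otimes V$ is moved by some $f^\bm$ to a vector killed by a power of $e$. This property passes to the subquotient $T'$, on which $f^\bm$ is injective. So $T'[e]\ne0$.
\end{proof}

\section{Simple Harish-Chandra modules}

\subsection{Preliminary lemmas}
We keep the notation of Section 3.

\begin{definition}\label{adm}
A highest weight $\Psi$ is \emph{$J$-admissible} if:
\begin{enumerate}[$($a$)$]
\item all $\Psi_i$, $i\in I$, are rational;
\item $\Psi_j\in\cp_j$ for every unmarked node $j\in J$;
\item for the marked node $o$ of each component $K$, we have $\Psi_o\notin\cp_o$ and $\Psi_o\in\cp_o\psi_o^{a,k}$ for some $a\in\C$ and some
$$k\in\begin{cases}\C&\text{if $K$ has type $A_n$, $n\ge2$},\\ \Z\cup\Lambda&\text{if $K$ has type $A_1$},\\ \{-\frac12\}&\text{if $K$ has type $C_n$}.\end{cases}$$
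\end{enumerate}
A vector $\bc\in\C^\Sigma$ is \emph{generic for $\Psi$} if, for each $K$ with $\bc_K=(c_1,\dots,c_n)$, none of the following numbers is an integer:
$$\begin{cases}c_1,\ \dots,\ c_n,\ \ \lambda_\Psi(h_o)-c_1-\dots-c_n&\text{in type }A_n,\\ 2c_1+c_2+\dots+c_n,\ \ c_2,\ \dots,\ c_n&\text{in type }C_n.\end{cases}$$
\end{definition}

In (c), we necessarily have $k\notin\Z_{\ge0}$ and $k\equiv\lambda_\Psi(h_o)\pmod\Z$.

\begin{lemma}\label{finite}
Let $\Psi$ be $J$-admissible. Then $L(\Psi)_\Sigma$ is a simple $Y_\Sigma$-module and a Harish-Chandra module, with socle $L(\Psi)$. At each $K$ it has the model $F^k_0$, where $k$ is as in Definition \ref{adm}.
\end{lemma}
\begin{proof}
Put $L=L(\Psi)$ and $N=L_J$. By Lemma \ref{hw}(b), the $f_\beta$ are injective on $L$. So $L$ embeds in $L_\Sigma$, and $L_\Sigma$ is simple. By (Y2), (Y3) and Lemma \ref{osc}, each $L_K$ is a subquotient of some $O^k\otimes V$ with $V$ finite dimensional. Localizing gives the models. Also, $N$ is a quotient of $\bigotimes_KL_K$, so it has bounded weight multiplicities. Hence $N_\Sigma$ has finite dimensional weight spaces. Put $\tau=\sum_{\beta\in\Sigma}\beta$. For each $\mu$ we then have
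\begin{equation}\label{deep}
(N_\Sigma)_{\mu-m\tau}=N_{\mu-m\tau}\qquad\text{for large }m.
\end{equation}

Let $\mathcal U$ be the unital subalgebra generated by the vectors of $\mathcal G$ with weight in $-(\Phi^+\setminus\Phi_J)$. It is stable under $\ad\mg_J$, and has only finitely many weights in each coset of $Q_J$. By (Y1), $L=\mathcal UN$. The identity
$$f_\beta^{-1}y=\sum_{m\ge0}(-1)^m(\ad f_\beta)^m(y)f_\beta^{-m-1}$$
shows that $\mathcal UN_\Sigma$ is stable under $f_\beta^{-1}$. So $L_\Sigma=\mathcal UN_\Sigma$, and
$$(L_\Sigma)_\mu=\sum_\gamma\mathcal U_\gamma\,(N_\Sigma)_{\mu-\gamma},$$
where $\gamma$ runs over a finite set depending only on $\mu+Q_J$. By \eqref{deep}, $(L_\Sigma)_{\mu-m\tau}=L_{\mu-m\tau}$ for large $m$. This space is finite dimensional by (Y2), and it has the same dimension as $(L_\Sigma)_\mu$.
\end{proof}

Let $\Psi$ be $J$-admissible and $\br=(\lambda_\Psi(z_\beta))_\beta$. By Theorem \ref{equiv}, $L(\Psi)_\Sigma\cong\mathcal N_\br\otimes E_\Psi$ for a simple $H$-module $E_\Psi$. We define the simple Whittaker module $X_\ba(\Psi)$ and its weightings by
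$$X_\ba(\Psi)=\mathcal B_\ba\otimes E_\Psi,\qquad T_J(\Psi,\bc)=\mathfrak W_{\br-\bc}(X_\ba(\Psi))\cong(L(\Psi)_\Sigma)^\bc.$$
For $J=\emptyset$, both are just $L(\Psi)$.

One Whittaker module can have several weightings with highest weight socle. The next lemma relates them.

\begin{lemma}\label{flip}
Let $T$ be a simple $Y_\Sigma$-module that is a Harish-Chandra module, with $\soc T=L(\Psi)$. Let $o$ be the marked node of $K$. Then $k=\ex\Psi_o$ is defined. If $k\notin\Z$, then the socle of $T^{(k+1)\be_o}$ is a highest weight module $L(\Psi')$, with
$$\ex\Psi'_o=-k-2\qquad\text{and}\qquad\Psi'_i=\Psi_i\ \text{ for }i\in J\setminus K.$$
\end{lemma}
\begin{proof}
Put $R=L(\Psi)_{\{o\}}$ and $Y_o=Y(\mg_{\{o\}})$. Since $f_o$ is bijective on $T$, the simple $Y_o$-module $R$ is infinite dimensional with bounded multiplicities. So $k$ is defined, and $R\cong M(k)\otimes V$ over $\sl_2$.

Let $k\notin\Z$ and $T'=T^{(k+1)\be_o}$. Regard $\widetilde R=\bigcup_mf_o^{-m}R$ as a subspace of $T'$. By \eqref{theta}, it is stable under $Y_o$, under $f_o^{-1}$ and under all $\xi_{i,r}$. It is simple over $Y_o[f_o^{-1}]$. The elements $x^+_{i,r}$ with $i\neq o$, and $\xi_{i,r}$ with $i\in J\setminus K$, commute with $f_o$ and so are unaffected by the twist. Hence the former kill $\widetilde R$, and $\xi_i(u)$ acts on $\widetilde R$ by $\Psi_i$ for $i\in J\setminus K$.

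By Lemma \ref{twist}, $\widetilde R\cong F^k_{k+1}\otimes V$ over $\sl_2$. In $F^k_{k+1}$ we have $e_ot^m=m(k-m+1)t^{m-1}$. So $t^{k+1}$ generates a copy of $M(-k-2)$, and $e_o$ is injective on the quotient. Therefore
$$R':=\widetilde R[e_o]\cong M(-k-2)\otimes V\qquad\text{over }\sl_2.$$
This space is stable under $Y_o$ and all $\xi_{i,r}$. It is simple over $Y_o$. Indeed, a nonzero submodule has localization $\widetilde R$, so the quotient by it is $f_o$-torsion. But all $\sl_2$-composition factors of $R'$ are Verma modules, so this quotient is zero.

Choose a common eigenvector $v'$ of the $\xi_{i,r}$ in the top weight space of $R'$. It is a highest weight vector for $Y$, say of highest weight $\Psi'$. Since $R'\cong L(\Psi'_o)$, we get $\ex\Psi'_o=-k-2$. Also $\Psi_i'=\Psi_i$ for $i\in J\setminus K$.

It remains to show that $Yv'=\soc T'$. Otherwise $L(\Psi')$ is a quotient of $Yv'/\soc T'$, whose localization is zero. But $\Psi'_i\notin\cp_i$ for every marked node $i$. So all $f_\beta$ are injective on $L(\Psi')$ by Lemma \ref{hw}(b), a contradiction.
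\end{proof}

\begin{lemma}\label{unique}
Let $\Psi,\Psi'$ be $J$-admissible. If $T_J(\Psi,\bc)\cong L(\Psi')_\Sigma$, then $\bc\in\Z^\Sigma$ and $\Psi=\Psi'$.
\end{lemma}
\begin{proof}
The vector $e_o$ and all root vectors of $\mg_{K\setminus\{o\}}$ are locally nilpotent on $L(\Psi')$. By Lemmas \ref{finite} and \ref{test}, they have nonzero kernels on $F^k_{\bc_K}$. We apply \eqref{ker}.
\begin{itemize}
\item In type $A_n$ with $n\ge2$, we get $\bc_K\in\Z^n$.
\item In type $A_1$, we get $c_1\in\Z$ or $c_1\in k+\Z$.
\item In type $C_n$, we get $2c_1,c_2,\dots,c_n\in\Z$.
\end{itemize}
Put $k_o=\ex\Psi_o$, so that $k_o\equiv k\pmod\Z$. Thus for each $K$ there are two possibilities. Either $\bc_K$ is integral, or $K$ has type $A_1$ or $C_n$, $k_o\notin\Z$ and $\bc_K\equiv(k_o+1)\be_o$ modulo $\Z^n$.

Apply Lemma \ref{flip} successively to all components of the second kind. For each of them we get $\ex\Psi'_o=-k_o-2$. By admissibility and Lemma \ref{exlem}, both $k_o$ and $-k_o-2$ then lie in $\Lambda$, which is impossible. So $\bc\in\Z^\Sigma$ and $L(\Psi)_\Sigma\cong L(\Psi')_\Sigma$. Taking socles gives $\Psi=\Psi'$.
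\end{proof}

\subsection{The classification}

\begin{proposition}\label{exhaust}
Let $M$ be a simple Harish-Chandra $Y$-module with $\cR(M)\supset\Phi^+$. Then $\Phi^{\rm c}(M)=\Phi_J$ for a special subset $J$, and $M\cong T_J(\Psi,\bc)$ with $\Psi$ $J$-admissible and $\bc$ generic for $\Psi$.
\end{proposition}
\begin{proof}
By Theorem \ref{fer}(b), $\Phi^{\rm c}(M)=\Phi_J$ for some $J\subset I$. For each component $K$, Theorem \ref{fer}(a) gives a simple $\mg_K$-submodule of $M$, and it is cuspidal. So $J$ is special by Theorem \ref{fer}(c).

For $\beta\in\Sigma$, both $e_\beta$ and $f_\beta$ are injective, hence bijective, on $M$. So $M$ is a simple $Y_\Sigma$-module. By Theorem \ref{mat}, $M$ has a model $F^k_{\bc_K}$ at each $K$. Combine the $\bc_K$ into $\bc\in\C^\Sigma$ and put $T=M^{-\bc}$. By Theorem \ref{equiv}, $M$ and $T$ are two weightings of the same simple Whittaker module.

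We first show that $\soc T$ is a highest weight module. At each $K$, $T$ has the model $F^k_0$. The vector $1\in F^k_0$ is killed by all positive root vectors of $\mg_K$, and by $f_j$ for the unmarked $j\in K$. By Lemmas \ref{test} and \ref{socle}(b), these elements are locally nilpotent on $\soc T$.

Next let $\mathfrak u$ be spanned by the $e_\alpha$ with $\alpha\in\Phi^+\setminus\Phi_J$. These are locally nilpotent on $M$. So $U(\mathfrak u)$ acts locally finitely by the PBW theorem, and the space of invariants $M^{\mathfrak u}$ is nonzero. This space is stable under $\mh+\mg_J$, so the $f_\beta$ are bijective on it. By \eqref{theta}, $\theta_{-\bc}(\mathfrak u)\subset\mathfrak u\,\C[f_\beta^{\pm1}\mid\beta\in\Sigma]$, which kills $M^{\mathfrak u}$. Thus every positive root vector is locally nilpotent on $\soc T$.

By Lemma \ref{hw}, $\soc T=L(\Psi)$, where $\Psi$ satisfies (a) and (b) of Definition \ref{adm}, and $\Psi_o\notin\cp_o$ for each marked node $o$. By Lemma \ref{flip} and \eqref{exp}, $\Psi_o\in\cp_o\psi_o^{a,k_o}$ with $k_o=\ex\Psi_o$. If $K$ has type $C$, then $k_o\in\frac12+\Z$. This is because $h_o$ has eigenvalues in $\frac12+\Z$ on the model, and hence on $T$.

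Suppose that $K$ has type $A_1$ or $C_n$ and $k_o\notin\Z\cup\Lambda$. Replace $T$ by $T^{(k_o+1)\be_o}$, changing $\bc$ accordingly. By Lemma \ref{flip}, the socle is again a highest weight module. Its exponent at $o$ lies in $\Lambda$, and its entries at $J\setminus K$ are unchanged. In type $C$, the new model $F^{-1/2}_{(k_o+1)\be_o}$ has all $\nu_j\in\Z$. So by \eqref{ker} and Lemmas \ref{test} and \ref{socle}(b), the unmarked $f_j$ are still locally nilpotent on the socle. Hence (b) is preserved.

After doing this for all such $K$, we have $k_o\in\Z\cup\Lambda$ in type $A_1$, and $k_o+\frac12\in\Z_{\ge0}$ in type $C$. In the latter case
$$\psi_o^{a,k_o}=\psi_o^{a,-1/2}\,\psi_o^{a+d_o/2,\,k_o+1/2}\in\cp_o\psi_o^{a,-1/2}.$$
So $\Psi$ is $J$-admissible, and $M\cong T^\bc\cong T_J(\Psi,\bc)$. All root vectors of $\mg_J$ are injective on $M$. Therefore $\bc$ is generic, by Lemmas \ref{finite} and \ref{test} and by \eqref{ker}.
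\end{proof}

For a $J$-admissible $\Psi$, put
$$S(J,\Psi)=J\cup\{i\in I\setminus J\mid\Psi_i\in\cp_i\text{ and }(\alpha_i,\alpha_j)=0\text{ for all }j\in J\}.$$

\begin{theorem}\label{main}
Let $\mg$ be any complex simple Lie algebra. Consider the modules
$${}^wT_J(\Psi,\bc),$$
where $J\subset I$ is special, $\Psi$ is $J$-admissible, $\bc\in(\C/\Z)^\Sigma$ is generic for $\Psi$, and $w$ is the shortest element of its coset in $W/W_{S(J,\Psi)}$. These are simple Harish-Chandra $Y(\mg)$-modules. Every simple Harish-Chandra $Y(\mg)$-module is isomorphic to exactly one of them.
\end{theorem}
\begin{proof}
Let $T=T_J(\Psi,\bc)$. It is a Harish-Chandra module by Lemma \ref{finite}. By Lemma \ref{test} and \eqref{ker}, all root vectors of $\mg_J$ are injective on $T$. So $T$ is simple by Lemma \ref{socle}(c).

The weights of $T$ lie in $\lambda_\Psi+\C\Phi_J-\sum_{i\notin J}\Z_{\ge0}\alpha_i$. Hence $e_\alpha$ is locally nilpotent for $\alpha\in\Phi^+\setminus\Phi_J$. It follows that $\Phi^{\rm c}(T)=\Phi_J$ and $\cR(T)=\cR_S$, where $S\setminus J$ consists of those $i\notin J$ for which $f_i$ is locally nilpotent. By Theorem \ref{fer}(b), these nodes are orthogonal to $J$. If $i$ is orthogonal to $J$, then $f_i$ commutes with all $f_\beta$. So it is locally nilpotent on $T$ if and only if it is so on $L(\Psi)$, that is, if and only if $\Psi_i\in\cp_i$. Thus $S=S(J,\Psi)$.

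Now let $M$ be any simple Harish-Chandra module. Write $\cR(M)=w\cR_S$ with $w$ shortest in $wW_S$. Then $M\cong{}^wM'$ with $\cR(M')=\cR_S$. By Proposition \ref{exhaust} and the last paragraph, $M'\cong T_J(\Psi,\bc)$ with $S=S(J,\Psi)$. So $M$ is in the list.

Finally, $\cR(M)$ determines $S$ and $w$, and then $\Phi^{\rm c}(M)$ determines $J$. If $T_J(\Psi,\bc)\cong T_J(\Psi',\bc')$, then twisting by $-\bc'$ gives $T_J(\Psi,\bc-\bc')\cong L(\Psi')_\Sigma$. By Lemma \ref{unique}, $\Psi=\Psi'$ and $\bc-\bc'\in\Z^\Sigma$.
\end{proof}

\begin{corollary}\label{tensor}
Simple cuspidal $Y(\mg)$-modules exist if and only if $\mg$ has type $A$ or $C$. Each of them is a subquotient of $F\otimes V$, where $F$ is a $Y$-module with one dimensional weight spaces and $V$ is a finite dimensional simple $Y$-module.
\end{corollary}
\begin{proof}
The cuspidal modules in Theorem \ref{main} are those with $J=I$. In this case $L(\Psi)$ is a subquotient of $O^k\otimes V$ over $Y$, by (Y3) and Lemma \ref{osc}. Localize, twist, and apply Lemma \ref{twist}.
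\end{proof}

\subsection{Simple Whittaker modules}
In this subsection $\mg$ has type $A$ or $C$ and $J=I$. Then $\C[z]=U(\mh)$, and each $E_\Psi$ is finite dimensional.

\begin{theorem}\label{whit}
\begin{enumerate}[$($a$)$]
\item The map $\Psi\mapsto E_\Psi$ is a bijection from the $I$-admissible highest weights to the isomorphism classes of finite dimensional simple $H$-modules. Hence the $X_\ba(\Psi)$ form a complete and irredundant list of the simple Whittaker modules $X$ of type $\ba$ with $\dim\Wh(X)<\infty$.
\item Let $M$ be a simple $Y$-module that is torsion free of finite rank over $U(\mh)$. Then $M$ is the unique simple $Y$-submodule of $P\otimes E_\Psi$, for a unique $I$-admissible $\Psi$ and a unique simple $\cd$-module $P$.
\end{enumerate}
\end{theorem}
\begin{proof}
(a) The map is injective by Lemma \ref{unique}. Let $E$ be a finite dimensional simple $H$-module. For $\beta\in\Sigma$, the Casimir element $\Omega_\beta=(h_\beta-1)^2+4e_\beta f_\beta$ lies in $\C[z]\otimes H$. It commutes with $f_\beta$, so it does not involve $z_\beta$. On the other hand, $z_\beta$ has coefficient $2$ in $h_\beta$. Hence the determinant of $e_\beta f_\beta$ on the $\br$-eigenspace of $\mathcal N_\br\otimes E$ is a nonzero polynomial in $\br$.

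Choose $\br$ so that none of these polynomials vanishes anywhere on $\br+\Z^\Sigma$. Then all $e_\beta$ are injective on $T=\mathcal N_\br\otimes E$, so $T$ is simple by Lemma \ref{socle}(c). Since $\Phi^{\rm c}(T)\supset\Sigma$, Theorem \ref{fer}(b) shows that $T$ is cuspidal. By Proposition \ref{exhaust}, $E\cong E_\Psi$ for some $\Psi$. The second statement follows from Theorem \ref{equiv}(a).

(b) Put $\widetilde M=\C(z)\otimes_{\C[z]}M$. The $f_\beta$ act semilinearly on this finite dimensional $\C(z)$-space. Suppose that $f_\beta v=0$ for some nonzero $v\in M$. Then $f_\beta$ is locally nilpotent on $M$, and hence nilpotent on $\widetilde M$. But
$$f_\beta^me_\beta^mv=\pm\, m!\,h_\beta(h_\beta+1)\cdots(h_\beta+m-1)v\neq0$$
for all $m$, a contradiction. So the $f_\beta$ are bijective on $\widetilde M$. Thus $M_\Sigma\subset\widetilde M$ is a simple $\cd\otimes H$-module.

The algebra $H$ acts on $\widetilde M$ by $\C(z)$-linear maps commuting with all $f_\beta$. Such maps are the solutions of a linear difference system with field of constants $\C$. So they form a finite dimensional space over $\C$. Therefore $M_\Sigma$ contains a finite dimensional simple $H$-module, which is some $E_\Psi$ by (a). It follows that $M_\Sigma\cong P\otimes E_\Psi$, where $P=\operatorname{Hom}_H(E_\Psi,M_\Sigma)$ is simple. Every nonzero $Y$-submodule of $M_\Sigma$ meets $M$, so $M$ is the only simple one. Conversely, any $P\otimes E_\Psi$ with $P$ simple that contains $M$ equals $M_\Sigma$. This gives uniqueness.
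\end{proof}

\begin{remark}
Theorem \ref{whit}(a) resembles the classification of finite dimensional simple modules over dominantly shifted Yangians, see \cite{HZ}. We have not identified $H$ with a shifted Yangian, and the proofs above do not need such an identification. It would be useful to have one, and to have an analogue of Theorem \ref{main} for quantum loop algebras.
\end{remark}

\end{document}
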